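\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ovl}{\overline}
\newcommand{\wtl}{\widetilde}
\newcommand{\wh}{\widehat}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\et}{\acute{e}t}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Undecidability of the \'etale Brauer--Manin obstruction]
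{Nodal curves and the undecidability of the \'etale Brauer--Manin obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be any number field. We prove that no algorithm decides whether
a smooth projective threefold over $k$ has empty \'etale Brauer--Manin set,
even if the threefold is known to violate the Hasse principle.
The proof simulates a register machine on the dual graphs of the inverse
images of a nodal curve in the \'etale covers of a surface, and turns an
accepting run into a Brauer class.

\medskip

\noindent Soit $k$ un corps de nombres. On montre qu'aucun algorithme ne
d\'ecide si l'ensemble de Brauer--Manin \'etale d'une vari\'et\'e projective
et lisse de dimension trois sur $k$ est vide, m\^eme si l'on sait que cette
vari\'et\'e ne satisfait pas au principe de Hasse. La preuve simule une
machine \`a registres sur les graphes duaux des images r\'eciproques d'une
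courbe nodale dans les rev\^etements \'etales d'une surface, et transforme
un calcul acceptant en une classe de Brauer.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth, projective, geometrically integral variety over a
number field $k$. The usual way to prove that $X$ has no $k$-point is to
show that one of the larger sets in the chain
$$X(k)\ \subset\ X(\A_k)^{\et,\Br}\ \subset\ X(\A_k)^{\Br}\ \subset\ X(\A_k)$$
is empty. Here $X(\A_k)^{\Br}$ is the set of adelic points orthogonal to the
Brauer group, introduced by Manin \cite{Manin}. The \'etale Brauer--Manin set
$X(\A_k)^{\et,\Br}$, introduced by Skorobogatov \cite{Sk1}, is obtained by
applying Manin's condition to all finite \'etale covers. It is also the set
cut out by descent under all linear algebraic groups \cite{D,Sk2}, and the
set cut out by the \'etale homotopy type \cite{HSch}. It can be non-empty when
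$X(k)$ is empty, as was shown by Poonen \cite{P} for threefolds and by
Harpaz and Skorobogatov \cite{HS} for surfaces.

One can decide from the equations of $X$ whether $X(\A_k)$ is empty, and it is
a basic problem whether the finer obstructions can be decided too.
Kresch and Tschinkel gave algorithms for the algebraic Brauer--Manin
obstruction \cite{KT1} and, on surfaces, for classes of bounded order
\cite{KT2}, when the geometric Picard group is torsion-free and explicitly
given. With Hassett they treated K3 surfaces of degree two \cite{HKT}.
No general effectivity result is known, see the discussion in \cite{V}.
In the other direction, a negative solution of Hilbert's tenth problem over
$\QQ$ has recently appeared \cite{H10}. It concerns the set $X(k)$, and
in view of the examples just mentioned it does not settle the problem
for the larger sets. We make no use of it.

In this paper we solve the problem for the \'etale Brauer--Manin obstruction.
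{\em For every number field $k$, there is no algorithm that decides whether
a smooth, projective, geometrically integral threefold $X$ over $k$ satisfies
$X(\A_k)^{\et,\Br}=\emptyset$} (Theorem \ref{main} and Corollary \ref{undec}).
The result is unconditional. All our threefolds have adelic points and
no rational points. What cannot be decided is whether the obstruction accounts
for this failure of the Hasse principle.

In Section \ref{LS} we encode a register machine in a linear system over the
group ring of a product of two free groups. In Section \ref{NC} we transfer the
system to the dual graph of a nodal curve on a surface.
This requires many covers of the surface that are trivial over each component of
the curve, and we obtain them from the Golod--Shafarevich inequality.
In Section \ref{BC} we construct a variety on whose covers a certain
quaternion algebra extends when the machine accepts, and never extends when the
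machine rejects. Section \ref{EBM} converts this into a statement about adelic
points.

Several ingredients have precedents. Register machines were used to prove
undecidability results for finite groups by Slobodskoi \cite{Sl} and
Kharlampovich \cite{Kh}; see also Bridson and Wilton \cite{BW}. Grabowski
\cite{Gr} encoded machines in group rings of lamplighter groups.
Curves whose fundamental group has large image in that of a surface, while
their components have finite image, were sought by Bogomolov and Katzarkov
\cite{BK} as counterexamples to Shafarevich's conjecture on holomorphic
convexity; a counterexample to that conjecture is given in \cite{Sh}.
Golod--Shafarevich towers over arithmetic surfaces are constructed in
\cite{Ch,KP}. Confining the rational points to one fibre of a map is Poonen's
device \cite{P}. From \cite{HS} we take the use in this fibre of a finite scheme
violating the Hasse principle, and the study of torsors over a singular curve
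by means of its incidence graph.

Number fields are subfields of $\ovl\QQ\subset\CC$. We write $\Gamma_K$ for the
absolute Galois group of $K$, and $\ovl X$ for the base change of $X$ to
$\ovl\QQ$. Unless stated otherwise, $\pi_1$ and $H_*$ refer to complex points,
and a {\em cover} is finite, \'etale and surjective. A {\em $2$-cover} is a cover
whose geometric monodromy group is a $2$-group.

\section{Linear systems over free groups} \label{LS}

We fix a deterministic register machine \cite{Mi} with initial state $q_0$ and
two final states $q_+$, $q_-$. Let $\NN_\pm$ be the set of inputs $n\geq 0$ on which
it halts in the state $q_\pm$. We choose the machine so that $\NN_+$ and $\NN_-$
are {\em recursively inseparable}: no decidable set contains $\NN_+$ and is
disjoint from $\NN_-$.

A group $\Lambda$ acts on the $\FF_2$-valued functions on a right $\Lambda$-set
$\Omega$ by $(\lambda\varphi)(\omega)=\varphi(\omega\lambda)$.
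All $\Lambda$-sets are assumed non-empty.

\begin{define}
A {\em system} over $\Lambda$ is a finite set of equations
$\sum_j a_{ij}c_j=\varepsilon_i$ in finitely many unknowns $c_j$, where
$a_{ij}\in\FF_2[\Lambda\times\Lambda]$ and $\varepsilon_i\in\FF_2$.
A {\em solution on $\Omega$} is a solution in functions
$c_j:\Omega\times\Omega\to\FF_2$, the $\varepsilon_i$ being read as
constant functions.
\end{define}

From now on $\Lambda$ is the free group on $x_1,\ldots,x_d,\mu_0,\ldots,\mu_d$,
where $d$ will be fixed in Proposition \ref{GS}. Put
$$\partial=\sum_{s=1}^d x_s(\mu_s-1),\qquad \eta=\mu_0-1.$$
A {\em counter of length $l$} on $\Omega$ is a sequence of functions
$\varphi_0,\ldots,\varphi_l$ on $\Omega$ such that
$$\partial\varphi_0=0,\quad \eta\varphi_0=1,\qquad
\partial\varphi_i=\varphi_{i-1},\quad \eta\varphi_i=0\quad (1\leq i\leq l).$$

\begin{prop}\label{machine}
From $n$ one can compute a system $\mathcal S_n$ over $\Lambda$ with the following
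properties. If $n\in\NN_+$, it has a solution on every $\Lambda$-set that
carries a sufficiently long counter. If $n\in\NN_-$, it has no solution on any
$\Lambda$-set.
\end{prop}
\begin{proof}
Choose distinct primes $p_0,p_1=2,p_2,\ldots,p_e$, where $e$ is the number of
registers. Encode the register contents $r_1,\ldots,r_e$ at time $t$ by
$N=p_0^t\prod p_i^{r_i}$, and let $m=p_1\cdots p_e$. A step of the machine
multiplies $N$ by $p_0p_i$, $p_0$ or $p_0/p_i$. The multiplier and the next state
depend only on the current state and on $N\bmod m$. So for each non-final state
$q$ and each $0\leq r<m$ there are a state $q'$ and integers $a\geq 1$, $b\geq 0$
such that the step is
\begin{equation}\label{step}
(q,\,mj+r)\longmapsto(q',\,aj+b).
\end{equation}
We regard (\ref{step}) as the edges of a graph on all pairs $(q,N)$ with $N\geq 0$.
If the machine halts on $n$, the connected component of $(q_0,2^n)$ is finite.
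Indeed, all its vertices lead to the same final vertex, each vertex has finitely
many predecessors, and each step raises the $p_0$-adic valuation of $N\neq 0$
by one.

Let $\partial_1,\eta_1$ and $\partial_2,\eta_2$ be the copies of $\partial,\eta$
in the two factors of $\Lambda\times\Lambda$. The system $\mathcal S_n$ has an
unknown $c_q$ for each state, and an unknown $c_{q,r}$ for each pair $(q,r)$ as
above. For each such pair we impose
\begin{align*}
\partial_1^m c_q&=\partial_2c_q, & \eta_1\partial_1^r c_q&=\eta_1c_{q,r},\\
\partial_1^a c_{q,r}&=\partial_2c_{q,r}, & \eta_2c_{q,r}&=\partial_1^b\eta_2c_{q'}.
\end{align*}
We add the equations $\eta_1\partial_1^{2^n}\eta_2c_{q_0}=1$ and $c_{q_-}=0$.

Write $c[i,j]=\eta_1\partial_1^i\eta_2\partial_2^jc$. Any solution satisfies
$$c_q[mj+r,0]=c_q[r,j]=c_{q,r}[0,j]=c_{q,r}[aj,0]=c_{q'}[aj+b,0].$$
Hence $c_q[N,0]=1$ along the whole run on the input $n$. If $n\in\NN_-$, this
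contradicts $c_{q_-}=0$.

If $n\in\NN_+$, let $\chi$ be the characteristic function of the component of
$(q_0,2^n)$. It has finite support and vanishes on the pairs $(q_-,N)$.
Given a long enough counter we can form
$$c_q=\sum_{i,j\geq 0}\chi(q,i+mj)\,\varphi_i\otimes\varphi_j,\qquad
c_{q,r}=\sum_{i,j\geq 0}\chi(q',i+aj+b)\,\varphi_i\otimes\varphi_j.$$
The equation $\eta_1\partial_1^r c_q=\eta_1c_{q,r}$ holds because $\chi$ is
constant along the edges (\ref{step}). The other equations follow at once from
the definition of a counter.
\end{proof}

Let $A$ be the quotient of the algebra
$\FF_2\langle\!\langle\xi_1,\ldots,\xi_d\rangle\!\rangle$ of non-commutative power
series by a proper closed ideal. Let $G\subset A^*$ be the closed subgroup generated by
the elements $1+\xi_s$. It acts on $A$ by left multiplication. We denote the
standard basis of $A^{d+1}$ by $e_0,\ldots,e_d$, and consider the pro-$2$ group
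$W=A^{d+1}\rtimes G$ with the homomorphism
\begin{equation}\label{std}
\Lambda\longrightarrow W,\qquad x_s\mapsto(0,1+\xi_s),\quad \mu_j\mapsto(e_j,1).
\end{equation}
The next lemma needs no information about $A$ except that it is infinite.

\begin{lem}\label{counter}
If $A$ is infinite, then for every $l$ some finite continuous quotient of $W$
carries a counter of length $l$.
\end{lem}
\begin{proof}
Order the positive words in the letters $1+\xi_s$ by length and then
lexicographically. Call a word reduced if its image in $A$ is not a linear
combination of images of smaller words. A prefix of a reduced word is reduced.
The words span a dense subspace of $A$, so there are infinitely many reduced words.
Thus we find linearly independent elements $g_0=1,g_1,\ldots,g_l$ of $A$ with
$g_i=g_{i-1}(1+\xi_{s_i})$. They stay independent in the quotient $A_0$ of $A$ by
some open ideal. Choose linear forms $\lambda_i$ on $A_0$ with
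$\lambda_i(g_j)=\delta_{ij}$.

Let $G_0$ be the image of $G$ in $A_0^*$, and let $Q=A_0^{d+1}\rtimes G_0$.
For $a=(a_0,\ldots,a_d)$ we have $(a,g)\mu_j=(a+ge_j,g)$ and
$(a,g)x_s=(a,g(1+\xi_s))$. Put $s_0=0$ and define
$$\psi_i(a,g)=\begin{cases}
\lambda_0(a_{s_0})\lambda_1(a_{s_1})\cdots\lambda_i(a_{s_i})&\text{if } g=g_i,\\
0&\text{otherwise.}\end{cases}$$
Adding $g_i$ to $a_j$ affects only the last factor of this product, and does so
only when $j=s_i$. Hence $(\mu_j-1)\psi_i=0$ for $j\neq s_i$, whereas
$\mu_{s_i}-1$ deletes the last factor. It follows that $\partial\psi_0=0$, that
$\partial\psi_i=\psi_{i-1}$ and $\eta\psi_i=0$ for $i\geq 1$, and that
$\eta\psi_0$ is the characteristic function of $\{g=1\}$. Left translations commute
with the action of $\Lambda$, so the functions
$\varphi_i(\omega)=\sum_{h\in G_0}\psi_i((0,h)\omega)$ form a counter.
\end{proof}

\begin{cor}\label{sys}
Assume that $A$ is infinite, and fix a subgroup $\Lambda_1\subset\Lambda$ of finite
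index. From $n$ one can compute a system $\mathcal S'_n$ over $\Lambda_1$ which has
a solution on a finite continuous quotient of $W$ if $n\in\NN_+$, and has no
solution on any $\Lambda_1$-set if $n\in\NN_-$.
\end{cor}
\begin{proof}
For a $\Lambda_1$-set $\Omega$ let $\Omega^\sharp=\Omega\times_{\Lambda_1}\Lambda$
be the induced $\Lambda$-set. Once coset representatives are chosen, a function on
$\Omega^\sharp\times\Omega^\sharp$ is a tuple of $[\Lambda:\Lambda_1]^2$ functions
on $\Omega\times\Omega$. The group $\Lambda\times\Lambda$ acts on these tuples by
monomial matrices with entries in $\Lambda_1\times\Lambda_1$, which do not depend
on $\Omega$. This rewrites $\mathcal S_n$ as a system $\mathcal S'_n$ whose
solutions on $\Omega$ are the solutions of $\mathcal S_n$ on $\Omega^\sharp$.
If $\Omega$ is itself a $\Lambda$-set, a solution of $\mathcal S_n$ on $\Omega$ pulls
back along $\Omega^\sharp\to\Omega$. Now apply Proposition \ref{machine} and
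Lemma \ref{counter}.
\end{proof}

\section{Nodal curves on Kodaira surfaces} \label{NC}

In this section the ground field is $\ovl\QQ$. By a {\em Kodaira surface} we mean a
smooth projective surface with a smooth morphism onto a curve of genus at least $2$,
whose fibres are connected of genus at least $2$. By Stein factorisation, a connected
cover of a Kodaira surface is again one.

\begin{define}
Let $Z$ be a nodal curve with smooth irreducible components on a smooth surface $V$.
A {\em cell} of $Z$ is a component or a node, that is, a vertex or an edge of the
dual graph. A {\em test} is a triple $(\nu,\nu',\varepsilon)$ consisting of two cells
and an element of $\FF_2$. Let $V'\to V$ be a cover, and let $Z'$ be the inverse
image of $Z$. A {\em solution on $V'$} of a list of tests is an $\FF_2$-valued
function $c$ on ordered pairs of components of $Z'$ such that
\begin{equation}\label{test}
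\sum_{i\supset\tilde\nu}\ \sum_{j\supset\tilde\nu'}c(i,j)=\varepsilon
\end{equation}
for every test $(\nu,\nu',\varepsilon)$ in the list and all cells
$\tilde\nu,\tilde\nu'$ of $Z'$ above $\nu,\nu'$. Each sum is over the one or two
components containing the given cell.
\end{define}

\begin{thm}\label{surf}
From $n$ one can compute a Kodaira surface $V$, a connected nodal curve
$Z^+\subset V$ with smooth components, a union $Z\neq Z^+$ of components of $Z^+$,
and a finite list of tests on $Z$, with the following properties.
\begin{enumerate}
\item The image of $\pi_1(Z^+)$ is dense in the pro-$2$ completion of $\pi_1(V)$.
\item Every class of positive degree in the $\FF_2$-cohomology of a $2$-cover of $V$
vanishes on a further $2$-cover.
\item If $n\in\NN_+$, the tests have a solution on a connected Galois $2$-cover of $V$
that is trivial over each component of $Z^+$.
\item If $n\in\NN_-$, the tests have no solution on any cover of $V$.
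\end{enumerate}
\end{thm}

The proof occupies the rest of this section. We denote pro-$2$ completions by a hat.
For a pro-$2$ group $H$ we write $H_j$ for the $j$-th term of the Zassenhaus
filtration. It consists of the $g$ such that $g-1$ lies in the $j$-th power of
the augmentation ideal of $\FF_2[[H]]$.

Let $C\subset\PP^2$ be the Fermat quintic, a curve of genus $6$, and let $\zeta$ be a
primitive fifth root of unity. The automorphisms
$h_1=\mathrm{diag}(1,\zeta,\zeta^2)$ and $h_2=\mathrm{diag}(1,\zeta,\zeta^3)$ have no
fixed points on $C$. The automorphism $h_1^{-1}h_2$ has order $5$, five fixed points,
and quotient $\PP^1$. Thus the graphs of $h_1$ and $h_2$ form a curve $Z_0$ with five
nodes, contained in the complement $S$ of the diagonal in $C\times C$.

Take a node of $Z_0$ as base point, and put $\pi=\pi_1(S)$ and $\Theta=\pi_1(C)$.
The first projection gives an extension
$$1\longrightarrow\Pi\longrightarrow\pi\longrightarrow\Theta\longrightarrow 1,$$
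and the two graphs give two splittings $\sigma_1,\sigma_2$. The group $\Pi$ is the
fundamental group of $C$ minus a point, so it is free of rank $12$. Let $t\in\Pi$ be a
loop around the puncture. The group $\Theta$ preserves the conjugacy class of $t$ and
acts trivially on $H_1(\Pi,\ZZ)=H_1(C,\ZZ)$. In particular it acts on $\wh\Pi$ through
a pro-$2$ group, so $\wh\pi=\wh\Pi\rtimes\sigma_1(\wh\Theta)$.

\begin{lem}\label{basic}
$(i)$ We have $\wh\Pi\cap\wh\pi_j=\wh\Pi_j$ for all $j$.

$(ii)$ The image of $\pi_1(Z_0)$ is dense in $\wh\pi$ and contains a basis of $\wh\Pi$.
\end{lem}
\begin{proof}
Let $I$ be the augmentation ideal of $\FF_2[[\wh\Pi]]$. Make $\wh\pi$ act on this
algebra, with $\wh\Pi$ acting by left multiplication and $\sigma_1(\wh\Theta)$ by
conjugation. Both subgroups act trivially on all $I^i/I^{i+1}$. Hence
$(g-1)\cdot 1\in I^j$ for $g\in\wh\pi_j$, which proves $(i)$.

We have $H_1(\pi,\FF_2)=H_1(C,\FF_2)^2$, and the two graphs contribute the classes
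$(x,h_1x)$ and $(x,h_2x)$. Since $h_1^{-1}h_2$ has odd order and quotient $\PP^1$, it
fixes no non-zero element of $H_1(C,\FF_2)$. So $h_2-h_1$ is invertible, and
$\pi_1(Z_0)$ maps onto $H_1(\pi,\FF_2)$. The image of $\pi_1(Z_0)$ in $\pi$ contains
$\sigma_1(\Theta)$, hence its intersection with $\Pi$ maps onto $H_1(\Pi,\FF_2)$.
This gives $(ii)$.
\end{proof}

We use the Golod--Shafarevich theorem in its weighted form, see \cite[\S\S 2--4]{E}.
Give the variables $\xi_s$ positive integer degrees, and let the degree of a power
series be the least degree of its monomials. If $0<\tau<1$, then the quotient of
$\FF_2\langle\!\langle\xi_1,\ldots,\xi_d\rangle\!\rangle$ by the closed ideal
generated by a family of series $f$ of positive degree is infinite as soon as
\begin{equation}\label{GSineq}
\sum_f\tau^{\deg f}<\sum_s\tau^{\deg\xi_s}-1.
\end{equation}
It will apply because the Zassenhaus filtration of $\wh\Theta$ grows slightly more
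slowly than that of $\wh\Pi$. For $A$ and $G$ as in Section \ref{LS} put
$\wtl W=A^{d+2}\rtimes G$. The group $W$ is the subgroup of $\wtl W$ where the last
coordinate is zero. It is also a retract of $\wtl W$.

\begin{prop}\label{GS}
There are an integer $d$, an infinite algebra $A$ as in Section \ref{LS}, an open
subgroup $\mathcal U\subset\wh\pi$ and a continuous surjection
$\rho:\mathcal U\to\wtl W$ such that
\begin{enumerate}
\item $\rho$ kills $\mathcal U\cap g\sigma_a(\wh\Theta)g^{-1}$ for all $g\in\wh\pi$
and $a=1,2$;
\item for some power $N$ of $2$, all $\wh\pi$-conjugates of $t^N$ lie in $\ker\rho$;
\item some homomorphism $\Lambda\to\pi_1(Z_0)$ has image mapping into $\mathcal U$,
and its composition with $\rho$ is $(\ref{std})$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $\tau$ with $1/12<\tau<6-\sqrt{35}$. The graded algebra of $\FF_2[[\wh\Theta]]$
has $12$ generators $a_i,b_i$ subject to $\sum[a_i,b_i]=0$. So it is spanned by the
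monomials not containing $a_1b_1$. Their generating series is $(1-12z+z^2)^{-1}$,
which converges at $z=\tau$. Therefore
\begin{equation}\label{conv}
\sum_j\dim(\wh\Theta_j/\wh\Theta_{j+1})\,\tau^j<\infty.
\end{equation}

Let $w,z_1,\ldots,z_{11}$ be a basis of $\wh\Pi$ in the image of $\pi_1(Z_0)$.
For $g\in\wh\Pi$ let $\deg g$ be the largest $j$ with $g\in\wh\Pi_j$. Let $H$ be the
kernel of the map $\wh\Pi\to\ZZ/2^r$ that sends $w$ to $1$ and the $z_i$ to $0$. It is
normal in $\wh\pi$. For $r=1$ it has the basis $z_i$, $[z_i,w]$, $w^2$. If
$\bar z_i=z_i-1$ and $\bar w=w-1$, the initial forms of these elements are $\bar z_i$,
$\bar w\bar z_i+\bar z_i\bar w$, $\bar w^2$. None of their leading monomials $\bar z_i$,
$\bar w\bar z_i$, $\bar w^2$ is a prefix of another, so these forms generate a free
algebra. Hence the degree on $\FF_2[[H]]$ induced from $\FF_2[[\wh\Pi]]$ is the weighted
degree attached to this basis. We repeat the argument with $w^2,w^4,\ldots$ in place of
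$w$. For any $r$ we obtain a basis $\mathcal B$ of $H$ with the same property. It lies
in the image of $\pi_1(Z_0)$, and consists of $w^{2^r}$ and of $11$ further elements in
each of the degrees $1,\ldots,2^r$.

Since $11\tau/(1-\tau)>1$, there is a $J$ with $11(\tau+\cdots+\tau^J)>1$. Put $d=11J$
and take $2^r>2J$. Name $x_1,\ldots,x_d$ the elements of $\mathcal B$ of degree at most
$J$, and choose $d+2$ other elements $\mu_0,\ldots,\mu_{d+1}$ of $\mathcal B$.

Let $D$ be so large that $\wh\Pi_D\subset H$, and put
$\mathcal U=H\rtimes\sigma_1(\wh\Theta_D)$. For every $j\geq D$ lift a basis of
$\wh\Theta_j/\wh\Theta_{j+1}$ to $\wh\Theta_j$. These lifts $\theta$ generate
$\wh\Theta_D$ topologically. Let $\mathcal R\subset H$ be the family of elements
$$[\sigma_1(\theta),h],\qquad
w^i\sigma_a(\theta)w^{-i}\sigma_1(\theta)^{-1},\qquad w^it^Nw^{-i},$$
where $h\in\mathcal B$, $a=1,2$ and $0\leq i<2^r$. By Lemma \ref{basic} $(i)$, the
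elements attached to $\theta\in\wh\Theta_j$ have degree at least $j$. The elements of the
third kind have degree at least $N$. In view of (\ref{conv}), the sum
$\sum_{g\in\mathcal R}\tau^{\deg g}$ tends to $0$ as $D$ and $N$ tend to infinity.

Map $\FF_2[[H]]$ to $\FF_2\langle\!\langle\xi_1,\ldots,\xi_d\rangle\!\rangle$ by sending
$x_s$ to $1+\xi_s$ and the rest of $\mathcal B$ to $1$. With $\deg\xi_s=\deg x_s$ this
map does not lower degrees. Let $A$ be the quotient by the closed two-sided ideal
generated by the images of the elements $g-1$ and of the Fox derivatives
$\partial g/\partial\mu_j$, for $g\in\mathcal R$ and $0\leq j\leq d+1$. The identity
$g-1=\sum_{h\in\mathcal B}(\partial g/\partial h)(h-1)$ shows that
$\deg(\partial g/\partial\mu_j)\geq\deg g-\deg\mu_j$. Thus (\ref{GSineq}) holds for
large $D$ and $N$, and $A$ is infinite.

Define $\rho:H\to\wtl W$ by $x_s\mapsto(0,1+\xi_s)$ and $\mu_j\mapsto(e_j,1)$, sending the
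rest of $\mathcal B$ to the identity. This map is surjective because $G$ spans a dense
subspace of $A$. The coordinates of $\rho(g)$ are the images in $A$ of the
$\partial g/\partial\mu_j$ and of $g$, so $\rho$ kills $\mathcal R$. The elements of the
first kind show that $\rho$ is invariant under conjugation by $\sigma_1(\wh\Theta_D)$. So
it extends to a homomorphism on $\mathcal U$ that is trivial on $\sigma_1(\wh\Theta_D)$.
Since $\wh\pi=\bigcup_iHw^i\sigma_a(\wh\Theta)$, the elements of the second and third kinds
give (1) and (2). Property (3) holds by the choice of $\mathcal B$.
\end{proof}

Choose an open normal subgroup of $\wh\pi$ contained in $\mathcal U$, modulo which $t$ has
order $N_0$ divisible by $N$. Let $V_0$ be the normalisation of $C\times C$ in the
corresponding cover of $S$. The branch curve is the diagonal, which is \'etale over $C$.
Hence $V_0$ is a Kodaira surface, as in \cite{Ko}. By Proposition \ref{GS}, the map $\rho$
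induces a homomorphism
$$\rho:\pi_1(V_0)\longrightarrow\wtl W.$$
Its image has open closure, and it kills the fundamental group of every component of the
inverse image $Z^+_0$ of $Z_0$. So its restriction to $\pi_1(Z_0^+)$ factors through the
fundamental group of the dual graph $\Delta_0$ of $Z_0^+$.

Let $\Lambda_1\subset\Lambda$ be the inverse image of $\pi_1(Z_0^+)\subset\pi_1(Z_0)$. This
is a free group of finite rank, and we fix a basis. Each basis element gives a closed walk
in $\Delta_0$. None of these data depends on $n$.

\begin{proof}[Proof of Theorem \ref{surf}]
The surface $V$ will be a connected $2$-cover of $V_0$, and $Z^+$ will be the inverse image
of $Z_0$. By Lemma \ref{basic} $(ii)$, the inverse image of $Z_0$ in any connected $2$-cover
of $S$ is connected. This gives (1).

The group $\pi_1(V_0)$ is a normal subgroup of $2$-power index in $\Pi'\rtimes\Theta$, where
$\Pi'$ is the quotient of $\Pi$ by the normal closure of $t^{N_0}$. Consider the subgroups
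$\Pi''\rtimes\Theta''$ of $\pi_1(V_0)$, where $\Pi''\subset\Pi'$ and $\Theta''\subset\Theta$
are characteristic of $2$-power index. As $\Theta$ acts trivially on $H_1(\Pi',\FF_2)$, they
define a cofinal system of $2$-covers of $V_0$. These covers are aspherical, and $\Pi''$ and
$\Theta''$ are fundamental groups of compact curves of positive genus. On such a curve, every
class of positive degree with coefficients in $\FF_2$ dies on a $2$-cover. Hence the direct
limit of the groups $H^p(\Theta'',H^q(\Pi'',\FF_2))$ is zero for $(p,q)\neq(0,0)$. This
proves (2).

\smallskip
{\em Choice of $V$.} The group $\wtl W$ acts on each finite quotient algebra $A_0$ of $A$ by
the affine maps given by its last coordinate. This action is transitive, and $W$ fixes $0$.
The stabilisers of $0$ in $\pi_1(V_0)$ therefore define connected $2$-covers $V\to V_0$ of
unbounded degree with two properties. They are trivial over each component of $Z_0^+$, so the
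dual graph $\Delta$ of $Z^+$ is a connected covering of $\Delta_0$. Moreover, our closed walks
lift to closed walks at one vertex of $\Delta$. These properties can be checked from
equations, so such covers can be found by enumeration.

Let $\Sigma\subset\Delta$ be the union of the lifted walks. The size of $\Sigma$ and the
valencies of $\Delta$ are bounded independently of $V$. So for any $L$ we can choose $V$ such
that $\Delta$ contains a simple path $p_0,p_1,\ldots,p_{L+1}$ meeting $\Sigma$ only in $p_0$.
We move the base point of the walks to $p_0$ along a simple path in $\Sigma$; their lengths
stay bounded. Let $Z$ be the union of the components corresponding to the vertices of $\Sigma$
and to $p_1,\ldots,p_L$.

Map $\Delta$ to $Z^+(\CC)$ by sending each vertex to a smooth point of its component, and each
edge to a path that passes from one component to the other through the corresponding node. A
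cover $V'\to V$ pulls back to a covering $\Delta'\to\Delta$. Its fibre $\Omega$ over $p_0$ is a
$\Lambda_1$-set. A solution of a list of tests on $V'$ gives a function on pairs of vertices of
$\Delta'$ above $Z$ which satisfies the analogue of (\ref{test}) for the vertices and edges of
$\Delta'$. We call such a function a solution on $\Delta'$. If $V'$ is trivial over each
component of $Z^+$, then $\Delta'$ is the dual graph of the inverse image of $Z^+$, and the two
notions of solution coincide.

\smallskip
{\em Choice of the tests.} We shall choose $L$ and the tests so that, for every covering
$\Delta'$, they have a solution on $\Delta'$ if and only if the system $\mathcal S'_n$ of
Corollary \ref{sys} has a solution on $\Omega$. By introducing new unknowns we may assume that
each equation of $\mathcal S'_n$ has one of the forms
$$z=\varepsilon,\qquad z+z'+z''=0,\qquad z=(\gamma,1)z',\qquad z=(1,\gamma)z',$$
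with $\gamma$ in the basis of $\Lambda_1$. Identify the fibre over each $p_a$ with $\Omega$ by
transport along the path. A function $c$ then assigns a function $z_{a,b}$ on
$\Omega\times\Omega$ to each point of the grid $\{1,\ldots,L\}^2$.

A test made of two vertices of the path imposes $z_{a,b}=\varepsilon$. A test made of an edge
and a vertex, with $\varepsilon=0$, imposes equality at two adjacent grid points. A {\em wire}
is a chain of such equalities. A test made of two edges, with $\varepsilon=0$, says that the sum
over the corners of a unit square is zero. Setting one corner to zero we obtain $z+z'+z''=0$.

To obtain $z_{1,b}=(\gamma,1)z_{1,b'}$, with $b'-b$ large enough, we use a wire in
$\Delta\times\Delta$ that leaves the grid. Its first coordinate goes from $p_1$ to $p_0$,
follows the closed walk of $\gamma$, and returns to $p_1$. Its second coordinate advances from
$p_b$ to $p_{b'}$, moving between any two consecutive steps of the first coordinate and at no
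other time. This wire does not meet itself, and its interior vertices lie in
$\Sigma\times\{p_b,\ldots,p_{b'}\}$. So it imposes exactly the stated relation, and disjoint
intervals $[b,b']$ give disjoint wires. The relations $z_{a,1}=(1,\gamma)z_{a',1}$ are obtained
by exchanging the factors.

Now draw the system in a square, with the terminals of the last two kinds of equation on the two
appropriate sides. Join the occurrences of each unknown by a tree of wires with vertices of
valency at most $3$. Where wires carrying $z$ and $z'$ cross, replace the crossing by three
additions that produce $s=z+z'$, $s+z$ and $s+z'$. This is the planar crossover of \cite{Mc}.
The result is a planar network with valencies at most $3$. It can be drawn in the grid, with
disjoint wires and squares, once $L$ is large. Such an $L$ is computable from $n$ and does not
depend on $V$. We impose no condition at the unused pairs of vertices. This gives the required
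tests.

\smallskip
Property (4) now follows from Corollary \ref{sys}. If $n\in\NN_+$, let $Q$ be a finite quotient
of $W$ on which $\mathcal S'_n$ has a solution. The composition
$\pi_1(V)\to\wtl W\to W\to Q$ defines a $Q$-torsor over $V$. It is trivial over each component
of $Z^+$, and its $\Lambda_1$-set $\Omega$ is isomorphic to $Q$. So the tests have a solution on
this torsor. Restricting the solution to a connected component proves (3).
\end{proof}

\section{Brauer classes on \'etale covers} \label{BC}

Fix a number field $k$ and an integer $n$, and take the data of Theorem \ref{surf}. Let $y$ be a
smooth point of $Z^+$ outside $Z$. Let $K\supset k$ be a totally imaginary number field over
which $V$, its fibration, the point $y$ and all components and nodes of $Z^+$ are defined. We
enlarge $K$ so that the choices made before Lemma \ref{const} are defined over it too.

Suppose that a geometrically connected $K$-variety has a marked $K$-point. Each characteristic
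open subgroup of its geometric pro-$2$ fundamental group then defines a geometrically connected
cover with a marked $K$-point, which is a torsor under a finite $K$-group scheme. We call these
covers {\em standard}.

Let $\wtl V$ be the blow-up of $V$ at the nodes of $Z$. A cell $\nu$ of $Z$ gives a curve
$Z_\nu\subset\wtl V$, namely a strict transform or an exceptional curve. Choose a point
$y_\nu\in Z_\nu(K)$ on no other such curve, and a local equation $t_\nu$ of $Z_\nu$ at $y_\nu$.
We also allow the index $\nu=0$, with $y_0=y$ and $t_0=1$.

The residues that we have to compute involve values of functions at points above the $y_\nu$,
and we have no control of these values. So we first construct an auxiliary factor $B$, whose
covers will turn them into squares. Take a smooth hyperplane section of $\wtl V$, in a suitable
embedding, that passes through all the $y_\nu$ and is not one of the $Z_\nu$. Let $B_0$ be a
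double cover of it, ramified at least at all its points of intersection with the curves $Z_\nu$.
Then $\pi_1(B_0)\to\pi_1(V)$ is surjective, so $B_0$ has genus at least $2$. Choose
$c_\nu\in B_0(K)$ above $y_\nu$. We may assume that $t_\nu$ is a square in the completed local
ring of $B_0$ at $c_\nu$. Let $B_1\to B_0$ be the connected cover with geometric Galois group
$H_1(B_0,\FF_2)$. Let $I$ be the set of its points above the $c_\nu$, which we may assume to be
$K$-points. Mark a point $i_0\in I$ above $c_0$, and put
$$B=B_1^{\,I},\qquad b=(i_0)_{i\in I},\qquad b^*=(i)_{i\in I}.$$

\begin{lem}\label{const}
Let $(V',y')$ be a standard cover of $(V,y)$, and put $\wtl V'=\wtl V\times_VV'$. Let
$f\in K(V')^*$ have even divisor outside the inverse image of $Z$, and satisfy $f(y')=1$. Then
for every large enough standard cover $B_1'$ of $(B_1,i_0)$ the following holds. Let $K'/K$ be a
finite extension such that $B'=(B_1')^I$ has a $K'$-point above $b^*$. At any $K'$-point of
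$\wtl V'$ above $y_\nu$ we can write $f=t_\nu^ah^2\alpha$, where $a\in\{0,1\}$, $h$ is a rational
function, and $\alpha$ is a local unit whose value is a square in $K'$.
\end{lem}
\begin{proof}
The local ring is factorial, so we can write $f=t_\nu^ah^2\alpha$ with $\alpha$ a unit. We have
to study the value of $\alpha$. The curve $B_0'=B_0\times_VV'$ is geometrically connected, and
$f$ restricts to a non-zero function on it with even divisor. Adjoining $\sqrt f$ gives an
\'etale double cover $B_0''\to B_0'$. By the condition on $t_\nu$, its fibre over a point above
$c_\nu$ is given by the square root of the corresponding value of $\alpha$. So it is enough to
arrange that $\Gamma_{K'}$ is contained in the open normal subgroup $\Gamma'\subset\Gamma_K$ of
elements that act trivially on the fibres of $B_0''\to B_0$ above all the $c_\nu$.

Let $\sigma\in\Gamma_K$ fix a point above $b^*$ in $(B_1')^I$ for every standard cover $B_1'$.
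By compactness, $\sigma$ fixes a pro-$2$ \'etale path on $\ovl B_1$ from $i_0$ to each $i\in I$.
Project these paths to $\ovl B_0$. The points $i$ above $c_0$ give a $\sigma$-invariant loop in
each class of $H_1(B_0,\FF_2)$. Such loops generate the pro-$2$ fundamental group, so $\sigma$
acts trivially on it. The other points $i$ give a $\sigma$-invariant path from $c_0$ to each
$c_\nu$. Hence $\sigma$ fixes all pro-$2$ paths from $c_0$ to $c_\nu$. Now $B_0''\to B_0$ is a
$2$-cover, and each of its geometric components contains a $K$-point above $c_0$, because
$f(y')=1$. Every point above $c_\nu$ is obtained by transporting such a $K$-point along a path.
Thus $\sigma\in\Gamma'$.

For a given $B_1'$, the elements of $\Gamma_K$ that fix a point above $b^*$ form a closed set.
These sets decrease as $B_1'$ grows, and their intersection lies in the open set $\Gamma'$.
So one of them lies in $\Gamma'$.
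\end{proof}

Let $F$ be the surface obtained from the affine plane with coordinates $u,v$ by blowing up
$(0,1)$ and $(1,0)$ and removing the strict transforms of the two axes. It is the union of
$\GG_m^2$ and two affine lines, which are the divisors of $u$ and $v$. It follows that
$\ovl F$ is simply connected, has only constant invertible functions, and has
$\Pic(\ovl F)=0$. The quaternion algebra $(u,v)$ is unramified on $F$. Put
$$U=(V\setminus Z)\times(V\setminus Z)\times F\times B.$$
We single out two kinds of divisorial valuation of $K(U)$, centred at $K$-points of
$\wtl V\times\wtl V\times\A^2\times B$.

\smallskip
(I) For each component $\nu$ of $Z$, take the order of vanishing at $(y_\nu,y,(1,1),b^*)$ and
the order of vanishing at $(y,y_\nu,(1,1),b^*)$.

\smallskip
(II) For each test $(\nu,\nu',\varepsilon)$ consider the point $(y_\nu,y_{\nu'},e,b^*)$, where
$e=(1,1)$ if $\varepsilon=0$ and $e=(0,0)$ if $\varepsilon=1$. Let $t$ be $t_\nu$ on the first
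factor, and let $t'$ be $t_{\nu'}$ on the second. Complete $t,t'$ to a regular system of
parameters by one more parameter on each copy of $\wtl V$, by parameters on $B$, and by
$$u-1,\ v-1\quad\text{if }\varepsilon=0,\qquad\quad u-t,\ v-t'\quad\text{if }\varepsilon=1.$$
Take the monomial valuation that gives weight $1$ to $t,t'$ and weight $2$ to the other
parameters.

\smallskip
Choose a smooth projective compactification $Y$ of $U$ with a morphism to $V\times V\times B$,
such that the boundary has strict normal crossings and each of these valuations is given by a
boundary component. Let $D_1,\ldots,D_r$ be the {\em other} boundary components, and let
$Y^\circ=Y\setminus\bigcup D_i$.

We want to allow arbitrary residues of order $2$ along the $D_i$. Let $\mathcal Y\to Y$ be the
root stack on which $D_i=2\mathcal D_i$ for all $i$. To return to varieties we use projective
bundles, as Kresch and Vistoli do in \cite{KV}. Let $\mathcal P$ be the fibre product over
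$\mathcal Y$ of the bundles $\PP(\OO^4\oplus\OO(\mathcal D_i)^4)$. This is a smooth
Deligne--Mumford stack. Its coarse space $P^c$ is projective, since a power of the tautological
bundle descends to a bundle that is ample relative to $Y$. The $i$-th copy of $\mu_2$ acts only
on the $i$-th factor $\PP^7$, where it fixes two copies of $\PP^3$. So the locus $P$ of points
with trivial stabiliser is a smooth open subvariety of $P^c$, whose complement has codimension at
least $5$. The inverse image of $Y^\circ$ in $P$ is $Y^\circ\times(\PP^7)^r$. The inverse image
of $D_i$ is twice a prime divisor, whose generic fibre over $D_i$ is geometrically integral.

We embed $F$ in $P$ as the product of $\{(y,y)\}\times F\times\{b\}$ and a $K$-point of
$(\PP^7)^r$.

\begin{prop}\label{brauer}
The natural map $\pi_1(P)\to\pi_1(V\times V\times B)$ is an isomorphism. Moreover:

$(i)$ If $n\in\NN_-$, then for every cover $P'\to\ovl P$ and every lifting of $\ovl F$ to $P'$
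the map $\Br(P')\to\Br(\ovl F)$ is zero.

$(ii)$ If $n\in\NN_+$, there are standard covers $V'$ of $V$ and $B_1'$ of $B_1$ with the
following property. The pullback $P'\to P$ of $V'\times V'\times(B'_1)^I$ carries a class
$\beta\in\Br(P')$ whose restriction to the copy of $F$ above the marked point is $(u,v)$.
\end{prop}
\begin{proof}
The kernel of the surjection $\pi_1(U)\to\pi_1(V\times V\times B)$ is normally generated by the
meridians of the components of $Z$ in the two factors. These are conjugate to the meridians of
the divisors (I), so they die in $Y^\circ$. Hence $\pi_1(Y^\circ)=\pi_1(V\times V\times B)$. This
isomorphism factors through the surjection $\pi_1(Y^\circ\times(\PP^7)^r)\to\pi_1(P)$, whence
the first claim.

\smallskip
Let us prove $(i)$. We work over $\CC$. Passing to a further cover, we may assume that $P'$ is
the pullback of a connected cover $V'\times V'\times B'$. We denote all pullbacks by a prime.
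Over $Y^{\circ\prime}$, a class in $\Br(P')$ comes from a class $\beta\in\Br(Y^{\circ\prime})$.
The description of the inverse images of the $D_i$ shows that the residues of $\beta$ on $Y'$ are
killed by $2$. So $2\beta$ is unramified on every smooth projective model. This applies to
$U^c=V'\times V'\times F^c\times B'$, where $F^c$ is the blow-up of $\PP^1\times\PP^1$ at $(0,1)$
and $(1,0)$.

The restriction of $\beta$ to $U'$ lifts to $H^2(U',\QQ/\ZZ)$, uniquely up to the image of
$\Pic(U^c)\otimes\QQ/\ZZ$. Hence $\beta$ has a well defined value on any class in $H_2(U',\ZZ)$
that vanishes in $U^c$. Since $2\beta$ extends to $U^c$, this value lies in
$\frac12\ZZ/\ZZ=\FF_2$. Let $m_i\in H_1(V'\setminus Z',\ZZ)$ be the meridian of a component $i$
of $Z'$, and let $\kappa\in H_2(F,\ZZ)$ be the class of a small torus $|u|=|v|=\delta$. Put
$$c(i,j)=\langle\beta,m_i\times m_j\rangle.$$
The group $\Br(\ovl F)$ embeds in $\Br(\ovl\GG_m^2)=\QQ/\ZZ$ by evaluation on $\kappa$. So if
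$\beta$ is non-zero on $\ovl F$, then $\langle\beta,\kappa\rangle=1$. We show that in this case
$c$ is a solution of the tests on $V'$, which contradicts Theorem \ref{surf} (4).

Let $(\nu,\nu',\varepsilon)$ be a test, and let $\tilde\nu,\tilde\nu'$ be cells above $\nu,\nu'$.
Lift the centre of the valuation (II) to a point whose first two coordinates lie on the curves
attached to $\tilde\nu$ and $\tilde\nu'$. The weighted blow-up of this point has a smooth chart
$$t=w,\qquad t'=w\theta,\qquad z_l=w^2z'_l,$$
where the $z_l$ are the parameters of weight $2$. The valuation is given by the divisor $w=0$.
For small $\delta$, this is the only component of the complement of $U'$ that meets the solid
torus $|w|\leq\delta$, $|\theta|=1$, $z'_l=0$. As $\beta$ is unramified along it, $\beta$ extends
by purity to a Zariski open set containing the solid torus. Therefore $\beta$ takes the value $0$
on the boundary torus $|t|=|t'|=\delta$, $z_l=0$. The meridian of the exceptional curve over a
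node is the sum of the meridians of the two branches, and $H_1(F,\ZZ)=0$. By the K\"unneth
formula, the class of the boundary torus is
$$\Big(\sum_{i\supset\tilde\nu}m_i\Big)\times\Big(\sum_{j\supset\tilde\nu'}m_j\Big)
+\varepsilon\kappa,$$
where $\varepsilon$ is read as the integer $0$ or $1$. Evaluating $\beta$ on it gives
(\ref{test}).

\smallskip
Let us prove $(ii)$. Let $c$ be a solution on a cover $V_1\to\ovl V$ as in Theorem \ref{surf} (3),
and mark a point of $V_1$ above $y$. By Theorem \ref{surf} (1), this pointed cover is determined by
its restriction to $Z^+$, and hence by a pointed connected covering of the dual graph $\Delta$.
Since $\Gamma_K$ acts trivially on $\Delta$, the pointed cover descends to $K$. The group
$\Gamma_K$ then acts on the covering graph by deck transformations that fix the marked vertex, so
it acts trivially. Thus each component $Z_i$ of the inverse image of $Z$ in $V_1$ is defined
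over $K$.

By Theorem \ref{surf} (2) and the Hochschild--Serre spectral sequence, restriction to the marked
point identifies $\varinjlim H^2(V',\mu_2)$ with $H^2(K,\mu_2)$. Here the limit is over the
standard covers $(V',y')$. The first Chern class of $\OO(Z_i)$ restricts to zero at a $K$-point.
Hence there is a standard cover $V'$ dominating $V_1$ on which every $\OO(Z_i)$ is a square. Choose
$f_i\in K(V')^*$ whose divisor is congruent modulo $2$ to the inverse image of $Z_i$. Since
$y\notin Z$, we can multiply $f_i$ by a square and a constant so that $f_i(y')=1$. Choose $B_1'$
such that Lemma \ref{const} holds for all the $f_i$. Write $f_i$ and $f'_i$ for these functions on
the first and second factors, and define
$$\beta=(u,v)+\sum_{i,j}c(i,j)\,(f_i,f'_j).$$
This class has order at most $2$ and is unramified on $U'$. It restricts to $(u,v)$ on the copy of
$F$ above the marked point.

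Consider a divisor of $Y'$ above one of the valuations (I) or (II), and let $L$ be the completion
of $K(Y')$ at this divisor. Its residue field contains the residue field of its centre on
$\wtl V'\times\wtl V'\times\A^2\times B'$, and this centre lies above $b^*$. So Lemma \ref{const}
applies. In case (I) it shows that either all the $f_i$ or all the $f'_j$ are squares in $L$.
Since $u$ is a square too, $\beta$ vanishes in $\Br(L)$. In case (II) the centre determines cells
$\tilde\nu,\tilde\nu'$ in $V_1$ above $\nu,\nu'$. Modulo squares in $L$, the function $f_i$ equals
$t$ if $Z_i\supset\tilde\nu$ and equals $1$ otherwise. The same holds for $f'_j$, $t'$ and
$\tilde\nu'$. By (\ref{test}) we obtain
$$\beta=(u,v)+\varepsilon\,(t,t')\quad\text{in }\Br(L).$$
If $\varepsilon=0$, then $u$ is a square in $L$. If $\varepsilon=1$, then $u/t$ and $v/t'$ are
squares in $L$. In both cases $\beta$ vanishes in $\Br(L)$.

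Thus $\beta$ is unramified on $Y^{\circ\prime}$. Its remaining residues disappear on $P'$, because
the inverse images of the $D_i$ have multiplicity $2$. By purity, $\beta\in\Br(P')$.
\end{proof}

\section{The \'etale Brauer--Manin set} \label{EBM}

An adelic point of $X$ {\em survives finite descent} if, for every torsor $X'\to X$ under a finite
group scheme, it lifts to an adelic point of some twist $X'_\xi$. It lies in $X(\A_k)^{\et,\Br}$ if
the lifting can always be chosen in $X'_\xi(\A_k)^{\Br}$. Both conditions are preserved by
morphisms. We need three known facts about smooth, projective, geometrically integral varieties.

\smallskip
(A) If $X'\to X$ is a geometrically connected torsor under a finite group scheme, then each point of
$X(\A_k)^{\et,\Br}$ lifts to $X'_\xi(\A_k)^{\et,\Br}$ for some twist $X'_\xi$. This is
\cite[Thm.~1.1]{Sk2}, combined with the equality of the descent set and the \'etale Brauer--Manin
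set \cite{D,Sk2}.

\smallskip
(B) Let an adelic point of a curve of positive genus survive finite descent. If its components at
the finite places lie in a fixed finite subscheme, then they are all equal to one rational point
\cite[Thms.~3.11 and 8.2]{St}.

\smallskip
(C) An adelic point $(x_v)$ survives finite descent if and only if the fundamental exact sequence
has a section whose restriction to each decomposition group is conjugate, under the geometric
fundamental group, to the section given by $x_v$ \cite[Thm.~2.1]{HSt}.

\begin{lem}\label{rigid}
Over a totally imaginary number field $K$, statement {\rm (B)} also holds for Kodaira surfaces.
\end{lem}
\begin{proof}
In this proof fundamental groups are \'etale. Let $V\to S$ be the fibration, let $(x_w)$ be the
adelic point, and let $s$ be a section given by (C). By (B), the images of the $x_w$ at the finite
places are all equal to a point $a\in S(K)$. Let $s_a$ be the section given by $a$, and let $\bar s$
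be the section for $S$ induced by $s$.

Suppose that $\bar s$ lifts to a geometrically connected cover $S'\to S$. Since $\bar s$ is locally
conjugate to $s_a$, the lifted section is locally given by points of $S'$ above $a$. By (C) and (B),
the curve $S'$ has a $K$-point above $a$. The inverse limit over $S'$ of these finite non-empty sets
of points is non-empty, so $\bar s$ is conjugate to $s_a$. We may therefore assume that $s$ and the
sections $s_w$ given by the $x_w$ all lie above $s_a$. They are then sections for the fibre $V_a$,
because the geometric fundamental group of $V$ is an extension of that of $S$ by that of $V_a$.

Let $w$ be a finite place. An element that conjugates the restriction of $s$ to $s_w$ maps to an
element $\gamma\in\pi_1(\ovl S)$ commuting with $s_a(\Gamma_{K_w})$. For a characteristic open
subgroup $N\subset\pi_1(\ovl S)$, the subgroup $\langle\gamma\rangle N$ is normalised by
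$s_a(\Gamma_{K_w})$, so it defines a curve over $K_w$. Its abelianisation is the Tate module of the
Jacobian of this curve. This module has no non-zero invariants, as the Jacobian has finite torsion
over $K_w$. Since $\langle\gamma\rangle N/N$ is abelian, we get $\gamma\in N$. Hence $\gamma=1$, and
the conjugating element lies in $\pi_1(\ovl V_a)$. Now (C) and (B), applied to $V_a$, finish the proof.
\end{proof}

The next lemma lets us confine adelic points, and not only rational points, to a finite set. It
requires no hypothesis on Tate--Shafarevich groups over $k$, because we take traces to $\QQ$, much as
in Kamienny's use of symmetric powers \cite{Ka}.

\begin{lem}\label{pin}
For every number field $k$ there are a smooth, projective, geometrically integral curve $T_0$ over $k$
and a finite subscheme of $T_0$ with a $k$-point, such that every adelic point of $T_0$ surviving finite
descent lies in this subscheme at all finite places.
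\end{lem}
\begin{proof}
Let $g(x)=x^3-x$, and let $E$ be the elliptic curve $y^2=g(x)$ over $\QQ$. The group $E(\QQ)$ is killed
by $2$, and the Tate--Shafarevich group of $E$ is finite \cite{R}. Hence
$\varprojlim\Sel^{(m)}(\QQ,E)=E(\QQ)$. An adelic point $(e_v)$ of $E_k$ that survives finite descent
comes from $\varprojlim\Sel^{(m)}(k,E)$. Applying corestriction, we obtain
\begin{equation}\label{trace}
2\sum_{v\mid p}\mathrm{Tr}_{k_v/\QQ_p}(e_v)=0\quad\text{for every prime }p.
\end{equation}

Let $\sigma$ range over the embeddings of $k$ in $\ovl\QQ$. Let $\Xi\subset\prod_\sigma\PP^1$ be the
image of $\{(e_\sigma):2\sum e_\sigma=0\}\subset\prod_\sigma E$ under the $x$-coordinates. This closed
set contains no line parallel to a coordinate axis. For $c\in k$ let $\Xi_c$ be the set of $(z_\sigma)$
such that $(z_\sigma+\sigma(c))\in\Xi$. Since $k$ is Zariski dense in $\prod_\sigma\GG_a$, a point that
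lies in all the $\Xi_c$ has its whole orbit under translations in $\Xi$. So it is $(\infty,\ldots,\infty)$.
By the noetherian property there are distinct $c_1,\ldots,c_l\in k$ such that
$\bigcap_j\Xi_{c_j}=\{(\infty,\ldots,\infty)\}$.

Let $T_0$ be the curve with function field $k\big(z,\sqrt{g(z+c_1)},\ldots,\sqrt{g(z+c_l)}\big)$. A product
of a non-empty set of the polynomials $g(z+c_j)$ has a simple root, namely its largest root for the
lexicographic order on $\CC=\mathbb R^2$. So $T_0$ is geometrically integral. Its function field embeds in
$k(\!(z^{-1/2})\!)$, so it has a $k$-point above $z=\infty$. For each $j$ there is a morphism $T_0\to E_k$
with $x=z+c_j$. Applying (\ref{trace}) to these morphisms, we see that an adelic point surviving finite
descent has $z=\infty$ at all finite places.
\end{proof}

We return to the field $K$ of Section \ref{BC}. A $k_v$-point of the Weil restriction $R_{K/k}(\GG_m^2)$ is a
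family of pairs $u_w,v_w\in K_w^*$, indexed by the places $w$ of $K$ above $v$.

\begin{lem}\label{finite}
There is a finite \'etale subscheme $M\subset R_{K/k}(\GG_m^2)$ with $M(k)=\emptyset$ and
$M(\A_k)\neq\emptyset$, such that $\sum_w\inv_w(u_w,v_w)=1/2$ for every adelic point of $M$.
\end{lem}
\begin{proof}
Choose distinct primes $p,q\equiv 1\bmod 8$, unramified in $k$, such that $p$ is a square modulo $q$. Put
$k_1=k(\sqrt p)$, $k_2=k(\sqrt q)$, $k_3=k(\sqrt{pq})$ and $M=\coprod\Spec(k_i)$. Every place of $k$ splits in
one of these quadratic extensions, so $M$ has adelic points. By Chebotarev's theorem there is a finite place
$v_0$ that splits in $k_1$ and is inert in $k_2$ and $k_3$.

Take a field factor of $K\otimes_kk_1$, and choose one of its places above each of the two places of $k_1$ over
$v_0$. Take the quaternion algebra over this factor that is ramified exactly at these two places. Take the split
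algebra over the other factors, and over $K\otimes_kk_2$ and $K\otimes_kk_3$. Writing these algebras as symbols
gives a morphism $M\to R_{K/k}(\GG_m^2)$. After multiplying the entries of the symbols by general squares, it is a
closed immersion. For any $k_v$-point of $M$, the sum $\sum_{w\mid v}\inv_w(u_w,v_w)$ is $1/2$ if $v=v_0$, and is
$0$ otherwise.
\end{proof}

Let $T=T_0^4$, let $T_\infty\subset T$ be the fourth power of the finite subscheme of Lemma \ref{pin}, and fix
$t_0\in T_\infty(k)$. Put
$$R=R_{K/k}(P)\times T,\qquad R^c=R_{K/k}(P^c)\times T,\qquad \Phi=R_{K/k}(F)\times\{t_0\}.$$
Then $M\subset\Phi\subset R$. The complement of $R$ and the inverse image of $T_\infty$ both have codimension at
least $4$ in the projective variety $R^c$. By Bertini's theorem, the intersection of $\dim R-3$ general
hypersurfaces of the same large degree through $M$ is a smooth projective threefold
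$$X=X_n\subset R$$
that meets the inverse image of $T_\infty$ only in $M$.

By the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, \S 1.2]{GM}, the inclusion in $R$ of
a general linear section of dimension $3$ is bijective on $\pi_i$ for $i\leq 2$ and surjective on $\pi_3$. The same
holds for $X$, because the smooth sections that avoid $R^c\setminus R$ form a smooth proper family over a connected
base. In particular, $X$ is geometrically integral, and every torsor $X'\to X$ under a finite group scheme extends
to a torsor $R'\to R$. The map $H^i(\ovl{R'},\mu_m)\to H^i(\ovl{X'},\mu_m)$ is bijective for $i\leq 2$ and injective
for $i=3$. By the Hochschild--Serre spectral sequence, $H^2(R',\mu_m)=H^2(X',\mu_m)$ for all $m$. Therefore
\begin{equation}\label{onto}
\Br(R')\longrightarrow\Br(X')\quad\text{is surjective.}
\end{equation}

We can now put everything together.

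\begin{thm}\label{main}
Let $k$ be a number field. There is an algorithm which, given $n$, produces the equations of a smooth, projective,
geometrically integral threefold $X_n$ over $k$ such that
\begin{enumerate}
\item $X_n(\A_k)\neq\emptyset$ and $X_n(k)=\emptyset$;
\item $X_n(\A_k)^{\et,\Br}\neq\emptyset$ if $n\in\NN_-$;
\item $X_n(\A_k)^{\et,\Br}=\emptyset$ if $n\in\NN_+$.
\end{enumerate}
\end{thm}
\begin{proof}
The curve $T_0$ does not depend on $n$, and the data of Theorem \ref{surf} are computable. The remaining steps are
blow-ups, resolution of singularities, the passage to $P^c$ (a relative $\mathrm{Proj}$ of an explicit ring of
invariants), Weil restriction, and finitely many choices subject to conditions that can be checked from equations.
The choices can be made by enumeration. So $X=X_n$ is computable from $n$. Note that the covers in Proposition
\ref{brauer} $(ii)$ play no part in its construction.

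By Lemma \ref{pin}, an adelic point of $X$ that survives finite descent lies in $M$ at all finite places. In
particular $X(k)=M(k)=\emptyset$. As $M(\A_k)\neq\emptyset$, this proves (1).

Let $n\in\NN_-$. We show that $M(\A_k)\subset X(\A_k)^{\et,\Br}$. Let $X'\to X$ be a torsor under a finite group
scheme, and extend it to $R'\to R$. The variety $\Phi$ has a $k$-point and is geometrically simply connected. So
after a twist we may assume that the inclusion of $\Phi$ lifts to $s:\Phi\to R'$. We claim that
$s^*\Br(R')$ consists of constant classes.

The variety $\ovl\Phi$ is a product of conjugates of $\ovl F$. These are simply connected with trivial Picard group.
By the K\"unneth formula, $\Br(\ovl\Phi)$ is the direct sum of their Brauer groups, and the summands are detected by
restriction to slices in which all coordinates but one are fixed. Each slice lies in a slice of $\ovl R$ that is the
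corresponding conjugate of $\ovl P$. Proposition \ref{brauer} $(i)$ is invariant under automorphisms of $\ovl\QQ$, so
it shows that $s^*\Br(R')$ vanishes on $\ovl\Phi$. Now $\ovl\Phi$ has trivial Picard group and only constant
invertible functions. Hence the kernel of $\Br(\Phi)\to\Br(\ovl\Phi)$ is the image of $\Br(k)$, which proves the claim.

By (\ref{onto}), every class in $\Br(X')$ restricts on $s(M)$ to the image of a class in $\Br(k)$. By the reciprocity
law, $s$ maps $M(\A_k)$ into $X'(\A_k)^{\Br}$. This proves (2).

Let $n\in\NN_+$, and suppose that $X(\A_k)^{\et,\Br}$ contains a point $x$. Take $V'$, $B'=(B_1')^I$, $P'$ and $\beta$
as in Proposition \ref{brauer} $(ii)$. Then $P'\to P$ is a torsor under the product $\mathcal G$ of the group schemes
of the standard covers involved. Its Weil restriction pulls back to an $R_{K/k}(\mathcal G)$-torsor $X'\to X$. By
Shapiro's lemma its twists are indexed by $\xi\in H^1(K,\mathcal G)$. By (A), the point $x$ lifts to a point
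$x'\in X'_\xi(\A_k)^{\et,\Br}$ for some $\xi$.

The image of $x'$ in $R_{K/k}\big((V'\times V'\times B')_\xi\big)$ survives finite descent. So does the corresponding
adelic point of $(V'\times V'\times B')_\xi$ over $K$, by \cite[Lemma 5.3]{St}. This variety is a product of two Kodaira
surfaces and of curves of genus at least $2$. At each finite place $x$ lies in $M$, so our point lies in the finite
fibre above $(y,y,b)$. By (B) and Lemma \ref{rigid}, its finite components are all equal to one $K$-point of this fibre.
Thus $\xi$ is trivial. After translating by an element of $\mathcal G(K)$, we may assume that this $K$-point is the
marked point.

The adelic point of $P'$ over $K$ defined by $x'$ therefore lies, at each finite place $w$, in the copy of $F$ above the
marked point. Its coordinates $(u_w,v_w)$ there come from a point of $M$. Let $\beta'\in\Br(X')$ be the corestriction of
the pullback of $\beta$ along the natural map $X'_K\to P'$. Since $K$ is totally imaginary, Lemma \ref{finite} gives
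$$\sum_v\inv_v\beta'(x'_v)=\sum_w\inv_w(u_w,v_w)=\frac12.$$
This contradicts $x'\in X'(\A_k)^{\Br}$, and proves (3).
\end{proof}

\begin{cor}\label{undec}
Let $k$ be a number field. No algorithm decides whether $X(\A_k)^{\et,\Br}$ is empty for every smooth, projective,
geometrically integral threefold $X$ over $k$ that violates the Hasse principle. The same holds for the descent
obstruction defined by all linear algebraic groups, and for the \'etale homotopy obstruction.
\end{cor}
\begin{proof}
Otherwise $\{n:X_n(\A_k)^{\et,\Br}=\emptyset\}$ would be a decidable set containing $\NN_+$ and disjoint from $\NN_-$.
The other two obstructions define the same set of adelic points, by \cite{D,Sk2} and \cite{HSch}.
\end{proof}

\begin{rem}
Both covers and Brauer classes are needed in our construction. The points of $M(\A_k)$ survive finite descent on $X_n$
for every $n$, because $M$ lies in the geometrically simply connected variety $\Phi$. On the other hand, the run of the
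machine is recorded on a cover whose degree cannot be bounded in advance. We do not settle the decision problem for the
ordinary Brauer--Manin set, nor the problem for the \'etale Brauer--Manin set of curves and surfaces.
\end{rem}

\end{document}
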